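\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\hp}{\hat p}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\proj}[1]{| #1 \rangle\langle #1 |}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Si}{Si}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
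\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Dynamics of a strongly coupled polaron: expansion to all orders and the range of validity of the Landau--Pekar equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Fr\"ohlich dynamics at large coupling $\alpha$ for an electron in the ground state of a coherent phonon field. We construct norm approximations of arbitrary order in $1/\alpha$, valid for all times of order $\alpha^2$ whenever the Pekar energy of the initial field is negative, and we obtain the optimal rate of convergence for the one-phonon density matrix. The energy threshold is sharp: at every positive energy there is an initial field for which, at a time of order $\alpha^2$, the state is not close to any product state. For the Pekar minimizer we give a norm approximation up to times of order $\alpha^3$. It shows that the polaron moves freely with the Landau--Pekar mass, and that the Landau--Pekar equations describe the electron for $t\ll\alpha^3$ but fail on the scale $\alpha^3$.\\
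\textbf{Keywords:} Fr\"ohlich polaron, Landau--Pekar equations, adiabatic expansion, effective mass.\\
\textbf{Mathematics Subject Classification:} 35Q40, 81V70.
\end{abstract}

\section{Introduction}

An electron in a polar crystal deforms the lattice around it and can be trapped by this deformation. In the Fr\"ohlich model the deformation is a quantum field. When the coupling constant $\alpha$ is large, this field should behave classically and obey, together with the electron, the equations of Landau and Pekar \cite{LaPe}. In the units used below, the electron evolves on the time scale $1$ and the field on the time scale $\alpha^2$.

Leopold, Mitrouskas, Rademacher, Schlein and Seiringer \cite{LMRSS} proved that the Landau--Pekar equations, supplemented by a Bogoliubov dynamics, approximate the Fr\"ohlich evolution in norm with an error $O(\alpha^{-1})$ for $|t|\le T\alpha^2$. The constant $T$ has to be small, because the proof needs a spectral gap for the electron. Feliciangeli, Rademacher and Seiringer \cite{FRS} removed this restriction for initial data with energy close to the minimum.

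In this paper we determine how far the approximation extends. It is the first term of a complete asymptotic expansion, which holds as long as the electron is bound. For negative energy this covers all times of order $\alpha^2$. The corresponding statement for general initial data is false, and we give a counterexample at every positive energy. For the state of minimal energy we follow the dynamics up to the longer time scale $\alpha^3$, on which the effective mass of the polaron appears.

\subsection{Model and results}

Let $\F$ be the bosonic Fock space over $L^2(\R^3)$, with vacuum $\Omega$, number operator $N$ and $[b_k,b_l^*]=\delta(k-l)$. We write $\Phi(f)=b(f)+b^*(f)$ and $W(f)=e^{b^*(f)-b(f)}$. On $\cH=L^2(\R^3)\otimes\F$ the Fr\"ohlich Hamiltonian is
\begin{equation}
H=-\Delta+\alpha^{-1}\Phi(G_x)+\alpha^{-2}N,\qquad G_x(k)=|k|^{-1}e^{-ik\cdot x},\qquad \alpha\ge1 .
\end{equation}
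It is defined as a quadratic form, with energy norm $\|\Psi\|_Q^2=\langle\Psi,(1-\Delta+\alpha^{-2}N)\Psi\rangle$. The operators in \cite{LMRSS} are $a_k=\alpha^{-1}b_k$, so the Weyl operator $W(\alpha^2\ph)$ there is $W(\alpha\ph)$ here. We consider $t\ge0$; negative times are analogous.

The Landau--Pekar equations are
\begin{equation}\label{LP}
i\partial_t\psi_t=h_{\ph_t}\psi_t,\qquad i\alpha^2\partial_t\ph_t=\ph_t+\sigma_{\psi_t},
\end{equation}
where $h_\ph=-\Delta+V_\ph$ and
\[
V_\ph(x)=2\Re\int\frac{dk}{|k|}\,e^{ik\cdot x}\ph(k),\qquad \sigma_\psi(k)=\frac1{|k|}\int dx\,e^{-ik\cdot x}|\psi(x)|^2 .
\]
Let $e(\ph)=\inf\operatorname{spec}h_\ph$, and let $\cE(\ph)=\|\ph\|^2+e(\ph)$ be the Pekar energy of the field. If $e(\ph)<0$, then $h_\ph$ has a unique positive normalized ground state $\psi_\ph$, with bounded reduced resolvent $R_\ph=(h_\ph-e(\ph))^{-1}(1-\proj{\psi_\ph})$.

\begin{assumption}\label{ass}
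The field $\ph_0\in L^2(\R^3)$ satisfies $e(\ph_0)<0$.
\end{assumption}

Our main interest is in the state
\begin{equation}\label{Psit}
\Psi_t=e^{-iHt}\big(\psi_{\ph_0}\otimes W(\alpha\ph_0)\Upsilon\big),
\end{equation}
where $\Upsilon\in\F$ is normalized and independent of $\alpha$. We denote by $(\psi_t,\ph_t)$ the solution of \eqref{LP} with data $(\psi_{\ph_0},\ph_0)$. The expansion is built on the following objects, which do not depend on $\alpha$. They are functions of the slow time $\tau=t/\alpha^2$, and a prime denotes $\partial_\tau$.

\begin{definition}\label{def}
Let $z_\tau$, $0\le\tau<T_*$, be the maximal solution in the set $\{e<0\}$ of
\begin{equation}\label{ALP}
iz_\tau'=z_\tau+\sigma_{\psi_{z_\tau}},\qquad z_0=\ph_0,
\end{equation}
and let $S(\tau)=\int_0^\tau dr\,(\Im\langle z_r,z_r'\rangle+\cE(z_r))$. The Bogoliubov dynamics is the unitary propagator on $\F$ given by
\[
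i\cU_\tau'=(N-A_\tau)\,\cU_\tau,\qquad \cU_0=1,\qquad A_\tau=\langle\psi_{z_\tau},\Phi(G_\cdot)R_{z_\tau}\Phi(G_\cdot)\psi_{z_\tau}\rangle_{L^2(\R^3)} .
\]
\end{definition}

Lemmas \ref{lem:flow} and \ref{lem:bog} justify this definition. Set $\F^\infty=\bigcap_kD(N^k)$ and $\cS^{\pm1}=\bigcap_kH^{\pm1}(\R^3)\otimes D(N^k)$.

\begin{theorem}\label{thm:main}
Let $\ph_0$ satisfy Assumption \ref{ass} and let $\Upsilon\in\F^\infty$. There are smooth functions $\xi_j:[0,T_*)\to\cS^1$, independent of $\alpha$ and with $\xi_0(\tau)=\psi_{z_\tau}\otimes\cU_\tau\Upsilon$, such that
\[
\Psi^{(n)}(t)=e^{-i\alpha^2S(\tau)}W(\alpha z_\tau)\sum_{j=0}^n\alpha^{-j}\xi_j(\tau)
\]
has the following property. For every $n\ge0$ and $T<T_*$ there is $C>0$ with
\begin{equation}\label{main}
\big\|e^{-iHt}\Psi^{(n)}(0)-\Psi^{(n)}(t)\big\|_Q\le C\alpha^{-n-1}\qquad\text{for all }0\le t\le T\alpha^2 .
\end{equation}
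If $\cE(\ph_0)<0$, then $T_*=\infty$.
\end{theorem}

\begin{remark}
For $n=0$, \eqref{main} bounds $\Psi_t-\Psi^{(0)}(t)$ in the energy norm. For $n\ge1$ the initial state contains correlations between the electron and the field, given by the recursion \eqref{perp}--\eqref{par}. By Lemma \ref{lem:adiab}, the gap of $h_{\ph_t}$ stays open for $t\le T\alpha^2$ if $T<T_*$ and $\alpha$ is large. In view of \cite[Remark 1.4]{LMRSS}, the estimate of \cite[Theorem 1.3]{LMRSS} therefore also holds in its original form for every $T<T_*$.
\end{remark}

Next we consider the reduced density matrices $\gamma_t^{\rm el}=\Tr_\F\proj{\Psi_t}$ and $\gamma_t^{\rm ph}(k,l)=\alpha^{-2}\langle\Psi_t,b_l^*b_k\Psi_t\rangle$.

\begin{theorem}\label{thm:dens}
Under the assumptions of Theorem \ref{thm:main}, let $\beta_0(k)=\langle\Upsilon,b_k\Upsilon\rangle$. For every $T<T_*$ there is $C>0$ such that, for $0\le t\le T\alpha^2$,
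\[
\big\|\gamma_t^{\rm el}-\proj{\psi_t}\big\|_{\rm tr}\le C\alpha^{-1},\qquad
\big\|\gamma_t^{\rm ph}-\proj{\ph_t}\big\|_{\rm tr}\le C\big(\alpha^{-1}\|\beta_0\|+\alpha^{-2}\big).
\]
\end{theorem}

For $\Upsilon=\Omega$ the phonon rate is $\alpha^{-2}$. The rate in \cite[Theorem 1.5]{LMRSS} is $\alpha^{-1/4}$, under an additional regularity assumption on $\ph_0$. Neither power in our phonon bound can be improved in this generality, as \eqref{gph} at $t=0$ shows.

The restriction to $T<T_*$ cannot be removed, even if one allows arbitrary product states as approximations. Let
\[
\mathrm{dist}(t)=\inf\big\{\|\Psi_t-\chi\otimes\Xi\|:\chi\in L^2(\R^3),\ \Xi\in\F\big\}.
\]

\begin{theorem}\label{thm:break}
For every $E>0$ there is a field $\ph_0$ satisfying Assumption \ref{ass}, with $\cE(\ph_0)=E$ and $T_*<\infty$, for which the following holds. If $\Upsilon=\Omega$, there are $c,C>0$ such that
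\begin{equation}\label{break}
\frac{c}{\alpha\,(T_*-\tau)^{3/2}}\le\mathrm{dist}(t)\le\|\Psi_t-\Psi^{(0)}(t)\|\le\frac{C}{\alpha\,(T_*-\tau)^{3/2}}
\end{equation}
whenever $C\alpha^{-2/3}\le T_*-\tau\le c$. In particular, at $t=T_*\alpha^2-C\alpha^{4/3}$, the distance of $\Psi_t$ from the product states and the distance of $\gamma_t^{\rm el}$ from the rank-one projections are bounded below as $\alpha\to\infty$.
\end{theorem}

\begin{remark}
Theorems \ref{thm:main} and \ref{thm:break} identify zero as the energy threshold for validity at all times of order $\alpha^2$. We do not decide the borderline case $\cE(\ph_0)=0$. For fixed $\tau$ close to $T_*$, \eqref{break} also shows that the error $\alpha^{-1}$ in the norm approximation of \cite{LMRSS} is optimal.
\end{remark}

Our last result concerns longer times. The functional $\cE$ has a unique radial minimizer $\ph^{\rm P}=-\sigma_{\psi^{\rm P}}$, where $\psi^{\rm P}=\psi_{\ph^{\rm P}}$ \cite{L}. It is a stationary solution of \eqref{ALP}, so $A_\tau=A$ is constant. Let $\cP=-i\nabla_x+d\Gamma(k)$ be the total momentum, and set
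\[
m=\tfrac23\|k\ph^{\rm P}\|^2,\qquad \Pi_j=\Phi(k_j\ph^{\rm P})\quad(j=1,2,3),\qquad H_\perp=N-A-\frac{\Pi^2}{2m}.
\]
The operators $\Pi_j$ commute with each other and with $H_\perp$. The quantity $m\alpha^4$ is the Landau--Pekar effective mass.

\begin{theorem}\label{thm:long}
Let $\ph_0=\ph^{\rm P}$. There is a strongly continuous unitary group $U(s)$ on $\F$, independent of $\alpha$ and commuting with $\Pi$ and $H_\perp$, such that for every normalized $\Upsilon\in\F$ and every $T>0$
\begin{equation}\label{long}
\Big\|\Psi_t-e^{-it\cE(\ph^{\rm P})}e^{-it\cP^2/(2m\alpha^4)}\Big(\psi^{\rm P}\otimes W(\alpha\ph^{\rm P})\,e^{-itH_\perp/\alpha^2}U(t/\alpha^3)\Upsilon\Big)\Big\|\to0
\end{equation}
as $\alpha\to\infty$, uniformly for $0\le t\le T\alpha^3$. If $\mu$ is the joint distribution of $\Pi$ in the state $\Upsilon$, then
\begin{equation}\label{spread}
\gamma^{\rm el}_{s\alpha^3}\to\int d\mu(p)\,\proj{\psi^{\rm P}(\,\cdot-sp/m)}
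\end{equation}
in trace norm, uniformly for $0\le s\le T$.
\end{theorem}

\begin{remark}
The Landau--Pekar equations predict $\gamma_t^{\rm el}\approx\proj{\psi^{\rm P}}$ at all times. The measure $\mu$ is absolutely continuous; for $\Upsilon=\Omega$ it is a centered Gaussian with covariance $m/2$. Hence the limit in \eqref{spread} is a mixed state for every $s>0$. The prediction is thus correct for $t=o(\alpha^3)$ and wrong for $t=s\alpha^3$. For $t=o(\alpha^3)$ the factor $U$ in \eqref{long} can be omitted. We do not obtain a rate in Theorem \ref{thm:long}.
\end{remark}

Section \ref{sec:prelim} collects estimates on the classical equations, the field operators and the Bogoliubov dynamics. The four theorems are proved in Sections \ref{sec:main}--\ref{sec:long}.

\paragraph{Comparison with the literature.}
The rigorous study of this problem began with \cite{FS,FG}, which treat general product states for $t\ll\alpha$. Times $t\ll\alpha^2$ were reached in \cite{G} for the Pekar minimizer and in \cite{LRSS} under Assumption \ref{ass}. The Bogoliubov correction was introduced in \cite{M} for the minimizer and in \cite{LMRSS} in general. To our knowledge, the longest times covered so far are of order $\alpha^2\log\alpha$. They come from the bound $C\alpha^{-1}e^{C|t|/\alpha^2}$, proved in \cite{M} for the minimizer and in \cite{FRS} for energies sufficiently close to the minimum. The idea of keeping the gap open by energy conservation is from \cite{FRS}. Unlike that paper, we need no gap that is uniform in $T$, and we do not track how our constants depend on $T$.

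The ansatz in Theorem \ref{thm:main} combines Hepp's method \cite{He} with Hagedorn's Born--Oppenheimer expansion \cite{Ha}. Expansions to all orders are known for the low eigenvalues of the confined polaron \cite{BM}; see \cite{AMZ} for higher-order coherent state dynamics in field theories without an adiabatic limit. Here we have to deal with the singular coupling $G_x\notin L^2$ and, for Theorem \ref{thm:break}, with a closing gap.

The interpretation of the zero modes of $N-A$ as the motion of the polaron is classical; see \cite{Gr}. The mass $m\alpha^4$ has been derived from the energy--momentum relation in \cite{MMS,BS,B}. Theorem \ref{thm:long} derives it from the time evolution, and uses from these works only the properties of the Pekar Hessian in \cite[Lemma 1.1]{MMS}, which rest on \cite{Len}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We put $\eps=\alpha^{-1}$. Constants $c,C$ do not depend on $\alpha$ or on time, and $\|\cdot\|$ is the norm of $L^2$, $\F$ or $\cH$, or an operator norm. We write $\langle\chi|\Psi\rangle\in\F$ for the partial inner product in the electron variable. Given a length $L>0$, we equip $H^{\pm1}$ and $H^{\pm1}\otimes\F$ with the norms
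\[
\|\chi\|_\pm=\|(1-L^2\Delta)^{\pm1/2}\chi\|.
\]
If no length is specified, $L=1$.

Let $\fr=\{f\in L^2:f(-k)=\overline{f(k)}\}$. This is a real Hilbert space and $L^2=\fr\oplus i\fr$. We have $\sigma_\psi\in\fr$, and $V_{if}=0$ for $f\in\fr$. Fix an orthonormal basis $(f_j)$ of $\fr$ and let $g_j=\frac12V_{f_j}$. These functions are real, and they are the coefficients of $G_x$ in this basis. Thus
\[
\sigma(\chi_1,\chi_2):=\frac1{|k|}\int dx\,e^{-ik\cdot x}\,\overline{\chi_1(x)}\chi_2(x)=\sum_j\langle\chi_1,g_j\chi_2\rangle f_j,\qquad\sigma_\psi=\sigma(\psi,\psi).
\]

\subsection{Properties of the Landau--Pekar equations}

\begin{lemma}\label{lem:basic}
For all $L>0$,
\begin{gather}
\sum_j\|g_j\chi\|_-^2\le2\pi^2L^{-1}\|\chi\|^2,\label{HS}\\
\|V_f\chi\|\le CL^{-1/2}\|f\|\,\|\chi\|_+,\qquad\|\sigma(\chi_1,\chi_2)\|\le CL^{-1/2}\|\chi_1\|_+\|\chi_2\|.\label{Vsig}
\end{gather}
\end{lemma}

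\begin{proof}
By Parseval's identity the left side of \eqref{HS} equals
\[
\int dp\,|\widehat\chi(p)|^2\int\frac{dk}{|k|^2(1+L^2|p+k|^2)}.
\]
By rearrangement, the inner integral is largest at $p=0$, where it is $2\pi^2/L$. The bounds \eqref{Vsig} follow by the Cauchy--Schwarz inequality and duality.
\end{proof}

On the open set $\{e<0\}\subset L^2$ the eigenvalue $e(\ph)$ is simple and isolated. By perturbation theory, $e(\ph)$, $\psi_\ph\in H^1$ and $R_\ph:H^{-1}\to H^1$ depend smoothly on $\ph$. Along a curve of fields, with subscripts omitted,
\begin{equation}\label{deriv}
e'=\langle\psi,V'\psi\rangle,\qquad\psi'=-RV'\psi,\qquad R'=-R(V'-e')R-|\psi\rangle\langle R\psi'|-|R\psi'\rangle\langle\psi| .
\end{equation}

\begin{lemma}\label{lem:flow}
Equation \eqref{ALP} has a unique maximal solution. It is smooth and conserves $\cE$. If $T_*<\infty$, then $e(z_\tau)\to0$ as $\tau\to T_*$. In particular, $T_*=\infty$ if $\cE(\ph_0)<0$.
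\end{lemma}

\begin{proof}
The vector field is smooth on $\{e<0\}$, and $\cE(z)'=2\Re\langle z+\sigma_{\psi_z},z'\rangle=0$. For normalized $\chi$, \eqref{Vsig} with $L=\|\nabla\chi\|^{-1}$ gives
\[
\langle\chi,h_z\chi\rangle\ge\|\nabla\chi\|^2-C\|z\|\,\|\nabla\chi\|^{1/2}\ge-C\|z\|^{4/3}.
\]
Conservation of $\cE$ therefore bounds $\|z\|$, and then $\|\psi_z\|_{H^1}$ and $\|z'\|$. If $T_*<\infty$, it follows that $z_\tau$ has a limit at $T_*$. By maximality, the continuous function $e$ vanishes there. Since $e(z_\tau)\le\cE(\ph_0)$, this cannot happen if $\cE(\ph_0)<0$.
\end{proof}

The next lemma is a version of the adiabatic theorem of \cite{LRSS} in which no gap is assumed for $h_{\ph_t}$. We use that \eqref{LP} is globally well-posed in $H^1\times L^2$, with $\|\psi_t\|_{H^1}+\|\ph_t\|\le C$ for all $t$ and $\alpha$ \cite[Lemma 2.1]{FG}.

\begin{lemma}\label{lem:adiab}
Let $T<T_*$. For large $\alpha$ and $0\le t\le T\alpha^2$, the gap of $h_{\ph_t}$ is bounded below by a positive constant, and
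\[
\|\ph_t-z_\tau\|+\inf_{\theta\in\R}\|e^{i\theta}\psi_t-\psi_{z_\tau}\|\le C\alpha^{-2}.
\]
\end{lemma}

\begin{proof}
By compactness, there is $\delta>0$ such that on the $\delta$-neighborhood of $\{z_\tau:\tau\le T\}$ the gap is bounded below, and $\psi_\ph$, $R_\ph$ and their first two derivatives are bounded. Consider the times before $\ph_t$ leaves this neighborhood. Write $\ph_t=u+iv$ with $u,v\in\fr$. Then $h_{\ph_t}=h_u$, and $u'=v$ and $u''=-u-\sigma_{\psi_t}$ are bounded. The function $\chi=\psi_u+i\eps^2R_u\psi_u'$ satisfies
\[
(i\eps^2\partial_\tau-h_u+e(u))\chi=-\eps^4(R_u\psi_u')'=O(\eps^4)\quad\text{in }L^2 .
\]
With $\theta=\int_0^tdr\,e(\ph_r)$, the function $e^{i\theta}\psi_t$ solves the homogeneous equation. Hence $\|e^{i\theta}\psi_t-\psi_u\|\le C\eps^2$, and $\|\sigma_{\psi_t}-\sigma_{\psi_u}\|\le C\eps^2$ by \eqref{Vsig}. So $\ph_t$ solves \eqref{ALP} up to $O(\eps^2)$, and Gr\"onwall's lemma gives $\|\ph_t-z_\tau\|\le C\eps^2$. For small $\eps$, therefore, $\ph_t$ does not leave the neighborhood.
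\end{proof}

\subsection{Bounds on creation and annihilation operators}

For a bounded operator $B$ on $L^2$ define the forms $b(BG)=\sum_jg_j\otimes b(Bf_j)$ and $\Phi(BG)=b(BG)+b(BG)^*$. For $B=1$ this is $\Phi(G_x)$. The following is a variant of \cite[Lemma 10]{FS}.

\begin{lemma}\label{lem:field}
For all $L>0$,
\[
|\langle\Theta,b(BG)\Psi\rangle|\le CL^{-1/2}\|B\|\,\|(N+1)^{1/2}\Theta\|\,\|\Psi\|_+ .
\]
In particular, $\Phi(BG)$ maps $\cS^1$ to $\cS^{-1}$, with bounds proportional to $L^{-1/2}\|B\|$.
\end{lemma}

\begin{proof}
The left side is at most $(\sum_j\|g_j\Theta\|_-^2)^{1/2}(\sum_j\|b(Bf_j)\Psi\|_+^2)^{1/2}$. Use \eqref{HS} and $\sum_jb^*(Bf_j)b(Bf_j)\le\|B\|^2N$. Applying the result in each particle sector, we can move the factor $N^{1/2}$ to $\Theta$.
\end{proof}

Taking $B=1$ and $L$ small, we recover the bound of Lieb and Yamazaki \cite{LY}: uniformly in $\alpha\ge1$,
\begin{equation}\label{form}
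c\|\Psi\|_Q^2\le\langle\Psi,(H+C)\Psi\rangle\le C\|\Psi\|_Q^2 .
\end{equation}

Our formal expansions leave remainders in $\cS^{-1}$ that need not lie in $\cH$. We remove them with the next lemma. Let $\Lambda_0=1-L^2\Delta+N$, and let $\cH_\pm$ be the Hilbert spaces with norms $\tn{\Psi}_\pm=\|\Lambda_0^{\pm1/2}(N+1)\Psi\|$.

\begin{lemma}\label{lem:UV}
Let $\widetilde\Phi=\Phi(BG)-\Phi(f)$. Then
\[
\tn{\widetilde\Phi\Psi}_-\le C\big(L^{-1/2}\|B\|+\|f\|\big)\tn{\Psi}_+ .
\]
If $\eps L^2(L^{-1/2}\|B\|+\|f\|)$ is smaller than a universal constant, then $\Lambda=\Lambda_0+\eps L^2\widetilde\Phi:\cH_+\to\cH_-$ is invertible and $\|\Lambda^{-1}\|\le2$.
\end{lemma}

\begin{proof}
Conjugation with $N+1$ multiplies the creation and annihilation parts of $\widetilde\Phi$ by bounded functions of $N$. So the first claim follows from Lemma \ref{lem:field}. The second follows by a Neumann series.
\end{proof}

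\subsection{Bogoliubov dynamics}

From now on $h,V,e,\psi,R$ and $\sigma=\sigma_\psi$ are evaluated at $z_\tau$, unless indicated otherwise. Define a nonnegative operator $K$ on $\fr$ by $K_{ij}=\langle g_i\psi,Rg_j\psi\rangle$, and extend it complex linearly to $L^2$. By \eqref{HS},
\begin{equation}\label{K}
\Tr K\le CL^{-1}\|R\|_{H^{-1}\to H^1},\qquad A_\tau=\sum_{i,j}K_{ij}\Phi(f_i)\Phi(f_j),
\end{equation}
and $K$ is smooth in $\tau$ with respect to the trace norm. By \eqref{deriv}, the derivative of the map $u\mapsto\sigma_{\psi_u}$ on $\fr$ is $-4K$.

\begin{lemma}\label{lem:bog}
The propagator $\cU_\tau$ exists on $[0,T_*)$. It and its inverse are bounded on each $D(N^k)$, locally uniformly in $\tau$. For $f\in\fr$,
\begin{equation}\label{B}
\cU_\tau^*\Phi(f)\,\cU_\tau=\Phi(B_\tau f),\qquad\cU_\tau^*\Phi(if)\,\cU_\tau=\Phi(B_\tau'f),
\end{equation}
where $B''=-B(1-4K)$, $B_0=1$ and $B_0'=i$.
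\end{lemma}

\begin{proof}
Diagonalizing $K$ shows that $A_\tau$, $[N,A_\tau]$ and $A_\tau'$ are bounded relative to $N+1$, locally uniformly in $\tau$. Under these bounds, \cite[Theorem 8]{LNS} provides a unitary propagator preserving the form domain of $N$, as in \cite[Lemma 2.9]{LMRSS}. Let $F=\min\{N+1,M\}^k$. Since $A_\tau$ changes $N$ by at most two, $\pm i[A_\tau,F]\le C_kF$ uniformly in $M$. Gr\"onwall's lemma gives the moment bounds. Finally, for $f\in\fr$,
\[
i[N-A_\tau,\Phi(f)]=\Phi(if),\qquad i[N-A_\tau,\Phi(if)]=-\Phi((1-4K)f).
\]
So matrix elements of the two sides of \eqref{B}, viewed as bounded functionals of $f$, solve the same linear initial value problem.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:main}

The last statement of the theorem is part of Lemma \ref{lem:flow}. We carry out the expansion in a form that also covers a closing gap. Consider either of the two cases
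\[
\text{(I)}\quad I=[0,T],\ L(\tau)=1,\qquad\qquad\text{(II)}\quad I=[0,T_*),\ L(\tau)=(T_*-\tau)^{-1},\ T_*\le1 .
\]
In both cases $L\ge1$, $0\le L'\le L^2$, and
\begin{equation}\label{int}
\int_0^\tau dr\,L(r)^a\le C_aL(\tau)^{a-1}\qquad\text{for }a>1 .
\end{equation}
For a smooth family $X(\tau)$, $\tau\in I$, we write $X\in\mathcal O(L^a)$ if $\|\partial_\tau^jX\|\le C_jL^{a+j}$ for all $j\geq 0$. Here the spaces $H^{\pm1}$ carry the norms at length $L(\tau)$. For vectors in $\cS^{\pm1}$ or $\F^\infty$ the bound is required with every weight $(N+1)^k$. For operators between these spaces we allow a loss of finitely many powers of $N+1$. Orders add under products, and $\partial_\tau$ raises the order by one.

We assume that
\begin{equation}\label{hyp}
V\in\mathcal O(L^{-2})\text{ from }H^1\text{ to }L^2,\qquad\|\psi\|_+\le C,\qquad\|R\|_{H^{-1}\to H^1}\le CL^2,\qquad B\in\mathcal O(1).
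\end{equation}
In case (I) this holds for every $T<T_*$, by compactness. Induction in \eqref{deriv}, together with Lemma \ref{lem:basic}, gives
\begin{equation}\label{orders}
e\in\mathcal O(L^{-2}),\quad\psi\in\mathcal O(1),\quad R\in\mathcal O(L^2),\quad\sigma\in\mathcal O(L^{-1/2}),\quad K\in\mathcal O(L).
\end{equation}
The bounds on the first $j$ derivatives in \eqref{orders} use only $j$ derivatives of $V$, and do not involve $B$.

\paragraph{The generator.}
Let $\cW_\tau=e^{-i\alpha^2S(\tau)}W(\alpha z_\tau)\,\cU_\tau$. The Weyl relations give
\begin{align*}
W(\alpha z)^*HW(\alpha z)&=h+\eps\Phi(G_x+z)+\eps^2N+\|z\|^2,\\
W(\alpha z)^*\,i\eps^2\partial_\tau W(\alpha z)&=\eps\Phi(iz')-\Im\langle z,z'\rangle .
\end{align*}
With \eqref{ALP} and \eqref{B} we obtain, in the sense of forms,
\begin{equation}\label{gen}
(H-i\eps^2\partial_\tau)\cW_\tau=\cW_\tau\big(h-e+\eps\Phi_\tau+\eps^2D\big),\qquad D=\widetilde A-i\partial_\tau ,
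\end{equation}
where
\[
\Phi_\tau=\Phi(BG)-\Phi(B\sigma),\qquad\widetilde A=\cU_\tau^*A_\tau\cU_\tau=\langle\psi|\Phi_\tau R\Phi_\tau|\psi\rangle .
\]
We have $\langle\psi|\Phi_\tau|\psi\rangle=0$. By Lemma \ref{lem:field}, $\Phi_\tau\in\mathcal O(L^{-1/2})$ from $\cS^1$ to $\cS^{-1}$. Moreover, $\widetilde A\in\mathcal O(L)$, and $\|\widetilde AY\|\le CL\|(N+1)Y\|$ by \eqref{K}.

\paragraph{The recursion.}
We solve
\begin{equation}\label{hier}
(h-e)\widetilde\xi_n+\Phi_\tau\widetilde\xi_{n-1}+D\widetilde\xi_{n-2}=0,\qquad n\ge0,
\end{equation}
with $\widetilde\xi_{-1}=\widetilde\xi_{-2}=0$ and $\widetilde\xi_0=\psi\otimes\Upsilon$. For $n\ge1$ put $\widetilde\xi_n=\psi\otimes Y_n+\widetilde\xi_n^\perp$, where
\begin{align}
\widetilde\xi_n^\perp&=-R\big(\Phi_\tau\widetilde\xi_{n-1}+D\widetilde\xi_{n-2}\big),\label{perp}\\
iY_n'&=i\langle\psi'|\widetilde\xi_n^\perp\rangle-\big\langle\psi\big|\Phi_\tau R\big(\Phi_\tau\widetilde\xi_n^\perp+D\widetilde\xi_{n-1}\big)\big\rangle,\qquad Y_n(0)=0.\label{par}
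\end{align}
Note that \eqref{par} also holds for $n=0$, with $Y_0=\Upsilon$ and $\widetilde\xi_0^\perp=0$.

Equation \eqref{perp} is the component of \eqref{hier} orthogonal to $\psi$. The parallel component vanishes for $n=0,1$. At order $n+2$, since $\langle\psi,\psi'\rangle=0$, it equals
\[
\langle\psi|\Phi_\tau\widetilde\xi_{n+1}^\perp\rangle+\langle\psi|D\widetilde\xi_n\rangle
=-\big\langle\psi\big|\Phi_\tau R(\Phi_\tau\widetilde\xi_n+D\widetilde\xi_{n-1})\big\rangle+\widetilde AY_n-iY_n'+i\langle\psi'|\widetilde\xi_n^\perp\rangle .
\]
The contribution of $\psi\otimes Y_n$ to the first term cancels $\widetilde AY_n$, and the rest vanishes by \eqref{par}. This proves \eqref{hier}.

Inductively, \eqref{perp} gives $\widetilde\xi_n^\perp\in\mathcal O(L^{3n/2})$, and \eqref{par} gives $Y_n'\in\mathcal O(L^{3n/2+1})$. By \eqref{int},
\begin{equation}\label{xin}
\widetilde\xi_n\in\mathcal O(L^{3n/2})\quad\text{in }\cS^1 .
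\end{equation}
The effective expansion parameter is therefore $\eta=\eps L^{3/2}$, which is nondecreasing in $\tau$. The vectors in the theorem are $\xi_n=\cU_\tau\widetilde\xi_n$.

\begin{proposition}\label{prop}
Assume \eqref{hyp} and let $n\ge2$. There are $\eta_0,C>0$ and, for $\tau\in I$ with $\eta\le\eta_0$, vectors $\zeta(\tau)$ with $\tn{\zeta}_+\le C\eta^{n+1}$, such that
\[
\Theta(\tau)=\cW_\tau\Big(\sum_{j=0}^n\eps^j\widetilde\xi_j+\zeta\Big)
\]
lies in $D(H)$ and satisfies $\|e^{-iHt}\Theta(0)-\Theta(\tau)\|\le C\eta^{n-1}$. In case (I), also $\|H\Theta(\tau)\|\le C$.
\end{proposition}

\begin{proof}
By \eqref{hier}, the operator $h-e+\eps\Phi_\tau+\eps^2D$ maps $\sum_{j\le n}\eps^j\widetilde\xi_j$ to
\[
\rho=\eps^{n+1}(\Phi_\tau\widetilde\xi_n+D\widetilde\xi_{n-1})+\eps^{n+2}D\widetilde\xi_n .
\]
By \eqref{xin}, $\tn{\rho}_-+L^{-1}\tn{\rho'}_-\le CL^{-2}\eta^{n+1}$. For small $\eta_0$, Lemma \ref{lem:UV} applies to $\Lambda=\Lambda_0+\eps L^2\Phi_\tau$, and it also gives $\|\Lambda'\|_{\cH_+\to\cH_-}\le CL$. Set $\zeta=-\Lambda^{-1}L^2\rho$. Then
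\[
\tn{\zeta}_++L^{-1}\tn{\zeta'}_+\le C\eta^{n+1}.
\]
Since $-\Delta+\eps\Phi_\tau=L^{-2}(\Lambda-N-1)$, the term $\rho$ cancels in \eqref{gen}, and
\begin{equation}\label{res}
(H-i\eps^2\partial_\tau)\Theta=\cW_\tau\big(V-e-L^{-2}(N+1)+\eps^2D\big)\zeta .
\end{equation}
The right side lies in $\cH$. As $\eps^2L=L^{-2}\eta^2$, its norm is at most $CL^{-2}\eta^{n+1}$.

The vector $\Theta$ lies in the form domain of $H$ and is continuously differentiable in $\cH$. Hence \eqref{res} implies $\Theta\in D(H)$. Duhamel's formula and \eqref{int} give
\[
\|e^{-iHt}\Theta(0)-\Theta(\tau)\|\le C\eps^{n-1}\int_0^\tau dr\,L(r)^{3(n+1)/2-2}\le C\eta^{n-1}.
\]
In case (I) we have $\eps^2\|\Theta'\|\le C$, so \eqref{res} also bounds $\|H\Theta\|$.
\end{proof}

To prove \eqref{main} we may assume that $\alpha$ is large, by \eqref{form}. Apply Proposition \ref{prop} in case (I), with $2n+3$ in place of $n$. The difference $\delta=e^{-iHt}\Theta(0)-\Theta(\tau)$ satisfies $\|\delta\|\le C\eps^{2n+2}$ and $\|H\delta\|\le C$. By \eqref{form},
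\[
\|\delta\|_Q^2\le C\|\delta\|\,(\|H\delta\|+\|\delta\|)\le C\eps^{2n+2}.
\]
Furthermore, $\|\cW_\tau X\|_Q\le C\|(N+1)^{1/2}X\|_+$, so that $\|\Theta(\tau)-\Psi^{(n)}(t)\|_Q\le C\eps^{n+1}$. Since $e^{-iHt}$ is uniformly bounded in the energy norm, \eqref{main} follows. \qed

\subsection{Proof of Theorem \ref{thm:dens}}

Again we may assume that $\alpha$ is large. The electron bound follows from \eqref{main} with $n=0$ and Lemma \ref{lem:adiab}, by taking the partial trace.

For the phonons, write $\xi=e^{i\alpha^2S}W(\alpha z)^*\Psi_t=\xi_0+r$. Since $W(\alpha z)\eps^2NW(\alpha z)^*\le2\eps^2N+2\|z\|^2$, the bound \eqref{main} gives $\|r\|+\eps\|N^{1/2}r\|\le C\eps$. In particular, $\|N^{1/2}\xi\|\le C$. With $\beta(k)=\langle\xi,b_k\xi\rangle$ and $\gamma_\xi(k,l)=\langle\xi,b_l^*b_k\xi\rangle$, we have
\begin{equation}\label{gph}
\gamma_t^{\rm ph}=\proj{z}+\eps\big(|z\rangle\langle\beta|+|\beta\rangle\langle z|\big)+\eps^2\gamma_\xi,\qquad\|\gamma_\xi\|_{\rm tr}=\|N^{1/2}\xi\|^2\le C .
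\end{equation}
For $\|f\|=1$,
\[
\langle f,\beta\rangle=\langle\xi_0,b(f)\xi_0\rangle+\langle r,b(f)\xi\rangle+\langle b^*(f)\xi_0,r\rangle .
\]
The first term is at most $C\|\beta_0\|$ by \eqref{B}, and the other two are $O(\eps)$. Thus $\|\beta\|\le C(\|\beta_0\|+\eps)$. Lemma \ref{lem:adiab} allows us to replace $z$ by $\ph_t$ with an error $O(\eps^2)$. \qed

\subsection{Proof of Theorem \ref{thm:break}}

\paragraph{Construction of the field.}
For $z=u+iv$ with $u,v\in\fr$, equation \eqref{ALP} reads $u''+u=-\sigma_{\psi_u}$, $v=u'$. We solve it backwards from the time at which the electron becomes unbound, using $s=T_*-\tau$ as variable and $L=1/s$. Let $\kappa=4\pi^3E$ and
\[
w(k)=-\frac{\mathbf 1(|k|\le\kappa)}{4\pi^2|k|},\qquad\text{so that}\qquad\|w\|^2=E,\qquad V_w(x)=-\frac{2\Si(\kappa|x|)}{\pi|x|},
\]
where $\Si(r)=\int_0^rdy\,y^{-1}\sin y$.

Consider $u=w\sin s+d$ with $d\in\fr$ and $\|d\|\le s^2$. The dilation $(\Gamma_s\chi)(x)=s^{3/2}\chi(sx)$ carries the standard norms of $H^{\pm1}$ to the norms $\|\cdot\|_\pm$, and
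\[
s^{-2}\Gamma_s^*h_u\Gamma_s=-\Delta-\frac{\sin s}{s}\,\frac{2\Si(\kappa|x|/s)}{\pi|x|}+s^{-2}V_d(x/s).
\]
By \eqref{Vsig}, the last term is $O(s^{1/2})$ as an operator from $H^1$ to $L^2$. Since $|1-\frac2\pi\Si(r)|\le C/(1+r)$, the function $|x|^{-1}(1-\frac2\pi\Si(\kappa|x|/s))$ tends to zero in $L^2$ as $s\to0$. The rescaled operator therefore converges to $-\Delta-|x|^{-1}$ in norm as a map from $H^1$ to $H^{-1}$, uniformly in $d$. Let $\psi_{\rm H}$ be the ground state of this limit. Perturbation theory gives
\begin{equation}\label{hyd}
s^{-2}e(u)\to-\tfrac14,\qquad\Gamma_s^*\psi_u\to\psi_{\rm H}\text{ in }H^1,\qquad\|R_u\|_{H^{-1}\to H^1}\le Cs^{-2}.
\end{equation}
By \eqref{Vsig} and \eqref{K}, for small $s$ we have $\|\sigma_{\psi_u}\|\le Cs^{1/2}$ and $\|K\|\le Cs^{-1}$. In particular, $d\mapsto\sigma_{\psi_u}$ is Lipschitz with constant $Cs^{-1}$.

Now consider the equation
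\[
d(s)=-\int_0^sdr\,\sin(s-r)\,\sigma_{\psi_{u(r)}},\qquad u(r)=w\sin r+d(r),
\]
in the unit ball of the space of continuous $d:(0,s_0]\to\fr$ with norm $\sup_ss^{-2}\|d(s)\|$. The right side has norm at most $Cs_0^{1/2}$ and Lipschitz constant at most $Cs_0$. For small $s_0\le1$ there is thus a solution, and it satisfies $\|d\|\le Cs^{5/2}$ and $\|\partial_sd\|\le Cs^{3/2}$.

Set $z_\tau=u(s)-i\partial_su(s)$ with $s=s_0-\tau$, and $\ph_0=z_0$. This solves \eqref{ALP}, and $T_*=s_0$ by \eqref{hyd}. Letting $s\to0$ in the conserved energy gives $\cE(\ph_0)=\|w\|^2=E$.

\paragraph{Verification of \eqref{hyp} in case (II).}
The bounds on $\psi$ and $R$ are contained in \eqref{hyd}. By Hardy's inequality, $\|V_w\chi\|\le CL^{-1}\|\chi\|_+$, and so $V_w\sin s\in\mathcal O(L^{-2})$.

Suppose that $\|\partial_\tau^id\|\le CL^{i-5/2}$ for $i\le j$. By \eqref{Vsig}, the bound on $V$ in \eqref{hyp} then holds up to $j$ derivatives, and hence so does \eqref{orders}. The equation $d''=-d-\sigma$ yields the bound on $d$ up to $j+2$ derivatives. By induction, $V\in\mathcal O(L^{-2})$ and \eqref{orders} holds.

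Next,
\[
B_\tau=e^{i\tau}+4\int_0^\tau dr\,\sin(\tau-r)B_rK_r,\qquad|\sin(\tau-r)|\,\|K_r\|\le\frac{C(\tau-r)}{T_*-r}\le C,
\]
with $C$ independent of $s_0$. Decreasing $s_0$ if necessary, we obtain from Gr\"onwall's lemma
\begin{equation}\label{Blow}
\|B_\tau-e^{i\tau}\|\le\tfrac12\qquad\text{for all }\tau<T_* .
\end{equation}
The integral equation then gives $\|B'\|\le CL$, and the differential equation gives $B\in\mathcal O(1)$.

\paragraph{Distance from product states.}
Apply Proposition \ref{prop} with $n=3$. Since $\Theta(0)$ differs from $\psi_{\ph_0}\otimes W(\alpha\ph_0)\Omega$ by $O(\eps)$, we have for $\eta\le\eta_0$
\begin{equation}\label{firstorder}
\cW_\tau^*\Psi_t=X+O(\eta^2+\eps),\qquad X=\psi\otimes\Omega+\eps\widetilde\xi_1 .
\end{equation}
With \eqref{xin} this proves the upper bound in \eqref{break}. The operator $\cW_\tau$ acts only on $\F$ and so preserves product vectors. It remains to show that $X$ is not close to one.

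Fix a real $\theta\in C_c^\infty(\R^3)$ with $\theta\ne0$ and $\theta\perp\psi_{\rm H}$. Let $\chi$ be the normalization of $(h-e)\Gamma_s\theta$. Then $\chi\perp\psi$, and by \eqref{perp}
\[
\langle\chi|\widetilde\xi_1\rangle=-b^*(B_\tau F)\Omega,\qquad F=\sigma(R\chi,\psi)=\frac{\sigma\big((1-\proj\psi)\Gamma_s\theta,\psi\big)}{\|(h-e)\Gamma_s\theta\|}.
\]
The denominator is at most $Cs^2$. By scaling and \eqref{hyd}, the numerator has norm $s^{1/2}(\|\sigma(\theta,\psi_{\rm H})\|+o(1))$, and $\sigma(\theta,\psi_{\rm H})\ne0$. With \eqref{Blow} we conclude that $\eps\|B_\tau F\|\ge2c_1\eta$ for some $c_1>0$ and all small $s$.

Let $\Xi$ be the normalization of $b^*(B_\tau F)\Omega$. The coefficients of $X$ with respect to $\{\psi,\chi\}\otimes\{\Omega,\Xi\}$ form the matrix
\[
\begin{pmatrix}1+O(\eta)&O(\eta)\\0&-\eps\|B_\tau F\|\end{pmatrix}.
\]
For a product vector the corresponding matrix is singular. If we change each entry above by at most $c_1\eta$, the determinant still has modulus at least $c_1\eta-O(\eta^2)$. So for small $\eta$, the distance of $X$ from the product vectors is at least $c_1\eta$.

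The error in \eqref{firstorder} is $O(\eta(\eta+s^{3/2}))$. It is smaller than $c_1\eta/2$ if $\eta$ and $s$ are small enough, which proves \eqref{break}. Finally, every rank-one projection $p$ on $L^2(\R^3)$ satisfies
\[
\|\gamma_t^{\rm el}-p\|_{\rm tr}\ge1-\Tr p\gamma_t^{\rm el}=\|\Psi_t-p\Psi_t\|^2\ge\mathrm{dist}(t)^2 .
\]
This gives the last statement. \qed

\subsection{Proof of Theorem \ref{thm:long}}\label{sec:long}

We write $\ph=\ph^{\rm P}$ and $\psi=\psi^{\rm P}$. The function $\ph$ is real and radial. By elliptic regularity, $\psi$ lies in every Sobolev space, and $|k|^j\ph\in L^2$ for all $j\ge0$. With $\Phi=\Phi(G_x-\sigma)$,
\[
H':=W(\alpha\ph)^*HW(\alpha\ph)-\cE(\ph)=h-e+\eps\Phi+\eps^2N .
\]
We subtract from $H'$ the kinetic energy of the polaron, which commutes with it. The remaining Bogoliubov Hamiltonian $H_\perp$ has pure point spectrum, and we can average the next order along its flow.

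\paragraph{Step 1: The spectrum of $H_\perp$.}
The operator $1-4K$ on $\fr$ is the Hessian of $\cE$ at $\ph$. By \cite{Len} and \cite[Lemma 1.1]{MMS}, it is nonnegative and its kernel is spanned by $ik_j\ph$, $j=1,2,3$. Moreover, $K$ is injective. Indeed, $Kf=0$ forces $V_f\psi$ to be a multiple of $\psi>0$, and $V_f\in L^6$ can be constant only if $f=0$.

Choose the $f_j$ as eigenvectors of $K$, with nonincreasing eigenvalues $\kappa_j$ and with $f_j=(2/m)^{1/2}ik_j\ph$ for $j\le3$. Put $\omega_j=(1-4\kappa_j)^{1/2}$. For $j\ge4$ we have $0<\omega_j<1$, and $\omega_j\to1$. Then
\[
N-A=\sum_j\Big(\tfrac14\Phi(if_j)^2+\tfrac14\omega_j^2\Phi(f_j)^2-\tfrac12\Big),
\]
and the first three terms add up to $\Pi^2/(2m)-\frac32$.

Factorize $\F=L^2(\R^3,dp)\otimes\F_\perp$, where the first factor describes the first three modes and $\Pi$ is multiplication by $p$. Then $H_\perp$ acts only on $\F_\perp$, as a sum of harmonic oscillators with frequencies $\omega_j$, $j\ge4$. Set
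\[
\Omega_{\rm B}=\exp\Big(\tfrac12\sum_{j\ge4}t_jb^*(f_j)^2\Big)\Omega,\qquad t_j=\frac{1-\omega_j}{1+\omega_j}\le4\kappa_j .
\]
Since $\sup t_j<1$ and $\sum t_j<\infty$, this vector lies in $\F^\infty$. It is a ground state of $H_\perp$. Let $\cD\subset\F^\infty$ consist of the polynomials in finitely many $b^*(f_j)$, $j\ge1$, applied to $\Omega_{\rm B}$. This space is dense, invariant under $\Pi$, and spanned by eigenvectors of $H_\perp$. We need two further facts.

First, the eigenspaces of $H_\perp$ in $\F_\perp$ are finite-dimensional. Otherwise, since $\omega_4>0$, infinitely many tuples $j_1\le\dots\le j_n$ of one length $n$ would have the same sum $\omega_{j_1}+\dots+\omega_{j_n}$. Along a subsequence, each index is constant or strictly increasing, and at least one increases. The sum is then nondecreasing and not constant, a contradiction.

Second, the phonon momentum $P=d\Gamma(k)$ maps $\cD$ into $\F^\infty$. We have $Kf_j=\sigma(\psi,Rg_j\psi)$, so Plancherel's identity and \eqref{HS} give
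\[
\sum_j\kappa_j^2\|kf_j\|^2\le C\|\psi\|_\infty^2\sum_j\|Rg_j\psi\|^2<\infty .
\]
Thus $[P,b^*(f_j)]=b^*(kf_j)$ with $kf_j\in L^2$. Also, $P\Omega_{\rm B}$ is obtained from $\Omega_{\rm B}$ by creating a pair with the square integrable kernel $\sum_jt_j(kf_j)\otimes f_j$.

\paragraph{Step 2: Dressed vectors.}
Define maps $J_j:\F^\infty\to\cS^1$ and $H_2,H_3:\F^\infty\to\F^\infty$ by $J_0Y=\psi\otimes Y$, $H_2=N-A$ and
\begin{gather*}
J_1=-R\Phi J_0,\qquad J_2=-R\Phi J_1,\qquad J_3=-R(\Phi J_2+NJ_1-J_1H_2),\\
H_3Y=\langle\psi|\Phi J_2Y\rangle .
\end{gather*}
Let $J=\sum_{j\le3}\eps^jJ_j$. Comparing powers of $\eps$ shows that
\[
\rho:=H'JY-\eps^2J(H_2+\eps H_3)Y=O(\eps^4)\quad\text{in }\cS^{-1}.
\]
Put $X(Y)=JY-\Lambda^{-1}\rho$, with $\Lambda=1-\Delta+N+\eps\Phi$ as in Lemma \ref{lem:UV}. This is linear in $Y$. As in \eqref{res}, we find that $X(Y)\in D(H')$ and
\begin{equation}\label{dress}
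X(Y)=\psi\otimes Y+\eps J_1Y+O(\eps^2),\qquad H'X(Y)=\eps^2X\big((H_2+\eps H_3)Y\big)+O(\eps^4).
\end{equation}
Here and below, errors are measured in $\cH$, as $\eps\to0$ with all other data fixed.

\paragraph{Step 3: The total momentum.}
Let $\hp=\eps W(\alpha\ph)^*\cP W(\alpha\ph)$. Its components commute strongly with each other and with $H'$. On $\psi\otimes\cD$ we have $\hp=\Pi+\eps\cP$. For $a\in\R^3$, the Weyl relations and the symmetry of $\ph$ give
\[
e^{ia\cdot\hp}=W\big(\alpha(e^{i\eps a\cdot k}-1)\ph\big)\,e^{i\eps a\cdot\cP}\longrightarrow e^{ia\cdot\Pi}
\]
strongly, locally uniformly in $a$. Consequently,
\begin{equation}\label{strong}
f(\hp)\to f(\Pi)\quad\text{strongly for all }f\in C_c(\R^3).
\end{equation}

The commutation relations give $[\Pi_j,\Phi]=i\partial_jV$. Differentiating $(h-e)\psi=0$ gives $\partial_j\psi=-R(\partial_jV)\psi$. Hence
\[
\Pi_jJ_1Y=J_1\Pi_jY+i\partial_j\psi\otimes Y .
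\]
Let $Y\in\cD$ and $f\in C_c(\R^3)$. The operator $f(\hp)\hp_j$ is bounded, and \eqref{dress} and \eqref{strong} imply
\begin{align*}
f(\hp)\hp_jX(Y)&=f(\hp)\Big(\psi\otimes(\Pi_j+\eps P_j)Y-i\eps\,\partial_j\psi\otimes Y+\eps\,\Pi_jJ_1Y\Big)+o(\eps)\\
&=f(\hp)X\big((\Pi_j+\eps P_j)Y\big)+o(\eps).
\end{align*}
We apply this a second time, to $\Pi_jY\in\cD$. For the term $\eps X(P_jY)$ it suffices to use \eqref{strong}. The result is
\[
f(\hp)\hp^2X(Y)=f(\hp)X\big((\Pi^2+\eps(P\cdot\Pi+\Pi\cdot P))Y\big)+o(\eps).
\]
Let $\widetilde H=H'-\eps^2\hp^2/(2m)$, defined by the joint spectral calculus. Let $\widetilde H_3=H_3-(P\cdot\Pi+\Pi\cdot P)/(2m)$, which maps $\cD$ to $\F^\infty$. With \eqref{dress} we obtain
\begin{equation}\label{Htilde}
\widetilde Hf(\hp)X(Y)=\eps^2f(\hp)X\big((H_\perp+\eps\widetilde H_3)Y\big)+o(\eps^3)\qquad\text{for }Y\in\cD .
\end{equation}

\paragraph{Step 4: Averaging.}
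Fix an eigenvalue $\lambda$ of $H_\perp$, with eigenprojection $Q_\lambda$ in $\F$. Take an orthonormal basis of its eigenspace in $\F_\perp$. Tensoring with the vacuum of the first three modes, which is a positive Gaussian in $p$, we obtain vectors $Z_1,\dots,Z_\nu\in\cD$. Since $\widetilde H_3Z_a\in\F^\infty$, the components of $Q_\lambda\widetilde H_3Z_a$ are Schwartz functions of $p$. Dividing by the Gaussian, we can write
\[
Q_\lambda\widetilde H_3Z_a=\sum_bM_{ba}(\Pi)Z_b
\]
with a continuous $\nu\times\nu$ matrix $M(p)$.

The space $(H_\perp-\lambda)\cD$ is dense in the range of $1-Q_\lambda$. Given $\delta>0$, we can therefore choose $Y_a\in\cD$ with
\[
\|(1-Q_\lambda)\widetilde H_3Z_a+(H_\perp-\lambda)Y_a\|\le\delta .
\]
Let $X_a=X(Z_a)+\eps X(Y_a)$. For $f\in C_c(\R^3)$ with $|f|\le1$, \eqref{Htilde} and \eqref{strong} give
\begin{equation}\label{quasi}
\Big\|(\widetilde H-\eps^2\lambda)f(\hp)X_a-\eps^3\sum_b(fM_{ba})(\hp)X_b\Big\|\le\eps^3(\delta+o(1)).
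\end{equation}

Take $c\in C_c(\R^3;\mathbb C^\nu)$, and choose $f=1$ on its support. Put
\[
c(s,p)=e^{-isM(p)}c(p),\qquad\Theta(s)=\sum_ac_a(s,\hp)X_a .
\]
The functions $c_a(s,\cdot)$ are uniformly bounded for $|s|\le T$. Multiplying \eqref{quasi} by $c_a(s,\hp)$ and summing gives
\[
\|(\widetilde H-\eps^2\lambda-i\eps^3\partial_s)\Theta(s)\|\le C\eps^3(\delta+o(1)),
\]
with $C$ independent of $\delta$. By \eqref{strong} and continuity in $s$, we have $\Theta(s)\to\psi\otimes\sum_ac_a(s,\Pi)Z_a$ uniformly for $|s|\le T$. We apply Duhamel's formula with $s=\eps^3t$, and let first $\eps\to0$ and then $\delta\to0$. This yields
\begin{equation}\label{avg}
\sup_{|t|\le T\alpha^3}\Big\|e^{-it\widetilde H}\,\psi\otimes\sum_ac_a(\Pi)Z_a-e^{-i\eps^2t\lambda}\,\psi\otimes\sum_ac_a(\eps^3t,\Pi)Z_a\Big\|\to0 .
\end{equation}

Since $e^{-it\widetilde H}$ is unitary and $c$ is arbitrary, $e^{-isM(p)}$ is unitary for all $s$ and $p$. Define $U(s)$ on $Q_\lambda\F=L^2(\R^3;\mathbb C^\nu)$ as multiplication by this matrix, and take the direct sum over $\lambda$. This is a strongly continuous unitary group that commutes with $\Pi$ and $H_\perp$. By linearity and density, \eqref{avg} implies that for every $\Upsilon\in\F$
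\[
\sup_{|t|\le T\alpha^3}\big\|e^{-it\widetilde H}\psi\otimes\Upsilon-\psi\otimes e^{-i\eps^2tH_\perp}U(\eps^3t)\Upsilon\big\|\to0 .
\]
As $e^{-itH'}=e^{-it\eps^2\hp^2/(2m)}e^{-it\widetilde H}$, this proves \eqref{long}.

\paragraph{Step 5: The electron density matrix.}
It suffices to consider sequences $\alpha\to\infty$ with $\eps^3t\to s$. Since $H_\perp$ has pure point spectrum, the vectors $e^{-i\eps^2tH_\perp}U(\eps^3t)\Upsilon$ lie in a compact set. We may assume that they converge to some $Y$. The distribution of $\Pi$ in $Y$ is again $\mu$.

Let $O=e^{i(k\cdot x-iy\cdot\nabla)}$ with $k,y\in\R^3$, and let $\vartheta=\eps^4t/(2m)$. From $O^*\cP O=\cP+k$ we get
\[
e^{i\vartheta\cP^2}Oe^{-i\vartheta\cP^2}=e^{i\vartheta k^2}Oe^{2i\vartheta k\cdot\cP}.
\]
Since $\vartheta\to0$, it follows from \eqref{long} and Step 3 that
\[
\Tr O\gamma_t^{\rm el}=\big\langle\psi\otimes Y,\,Oe^{i\eps^3t\,k\cdot\hp/m}\,\psi\otimes Y\big\rangle+o(1)\longrightarrow\langle\psi,O\psi\rangle\int d\mu(p)\,e^{isk\cdot p/m}.
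\]
The limit equals $\Tr O\gamma$, where $\gamma$ is the right side of \eqref{spread}. Integrals of the operators $O$ against Schwartz functions of $(k,y)$ are norm dense in the compact operators. Hence $\gamma_t^{\rm el}\to\gamma$ weakly, by dominated convergence. Both sides are nonnegative with trace one, so the convergence holds in trace norm \cite[Theorem 2.21]{Si}. \qed

\end{document}
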